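\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\A{\mathbf A}
\def\M{\mathbf M}
\def\PP{\mathbf P}
\def\Hom{\operatorname{Hom}}
\def\gr{\operatorname{gr}}
\def\tr{\operatorname{tr}}
\def\ch{\operatorname{ch}}
\def\image{\operatorname{image}}
\def\coker{\operatorname{coker}}
\def\pt{\mathrm{pt}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title{The monodromy pairing in higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
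We prove Deligne's weight--monodromy conjecture, together with independence of $\ell$, for projective semistable varieties over a $p$-adic field, $p$ odd, when the strata of the double locus of the special fiber are of CM type. The components of the special fiber are arbitrary. The conjecture follows, in every dimension, for all varieties whose reduction has only ordinary double points. Their monodromy is given by an integral, positive definite pairing, as it is for curves. For arbitrary varieties, the conjecture is reduced to the agreement of homological and numerical equivalence for motivated cycles.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $K$ be a finite extension of $\Q_p$, with valuation $v$, and let $X$ be a smooth projective variety over $K$. Suppose first that $X$ is a curve with a nodal model, whose local equation at the node $x$ is $st=b_x$. The first homology group $Y$ of the dual graph lies in the free abelian group on the nodes, and inertia acts on the $\ell$-adic cohomology of $X$ through the pairing~\eqref{eqn:pairing} on $Y$:
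\begin{equation} \label{eqn:pairing}
(a,a')\mapsto \sum_x v(b_x)\,a_xa'_x
\end{equation}
This pairing is integral, independent of $\ell$, and positive definite. Grothendieck proved that the monodromy pairing of any semistable abelian variety has the same three properties \cite[IX, Th\'eor\`eme~10.4]{SGA7}. Wise explained the first two by deriving all of its realizations from one logarithmic $1$-motif \cite{Wise}.

In higher degree there is no $1$-motif to appeal to, and even nondegeneracy is conjectural. For $\ell\ne p$, let $W$ be the filtration of $H^i(X_{\overline K},\Q_\ell)$ by Frobenius weights and let $N$ be the logarithm of the monodromy. Deligne's \emph{weight--monodromy conjecture} \cite{HodgeI} says that~\eqref{eqn:wm} is an isomorphism for all $i,j\ge0$:
\begin{equation} \label{eqn:wm}
N^j:\gr^W_{i+j}H^i(X_{\overline K},\Q_\ell)\to\gr^W_{i-j}H^i(X_{\overline K},\Q_\ell)(-j)
\end{equation}
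The difficulty appears already when $X$ has odd dimension and its reduction has only ordinary double points. The Picard--Lefschetz formula then expresses $N$ by~\eqref{eqn:pairing}, restricted to the space of $\Q_\ell$-linear relations among certain cycles on the resolved special fiber. A sum of squares can be degenerate on an $\ell$-adic subspace. To exclude this, one would like to know that the relations are defined over $\Q$, and this is a question about cycles on a variety that need not lift to characteristic zero.

In this paper we assume that $p$ is odd. Our main result, Theorem~\ref{thm:main} with Corollary~\ref{cor:cm}, is the following. \emph{Suppose that $X$ has a projective, strictly semistable model in which all intersections of two or more components of the special fiber are of CM type. Then the weight--monodromy conjecture holds for $X$ and all $\ell\neq p$, the local $L$-factors of $X$ are independent of $\ell$ in every degree, and the monodromy pairings are polarizations of motives that do not depend on $\ell$.} Nothing is assumed about the components themselves. Varieties of CM type (Section~\ref{sec:cm}) include all curves and abelian varieties over finite fields, all varieties whose cohomology is algebraic, and all surfaces without repeated Frobenius eigenvalues on the transcendental part of $H^2$.

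In particular, \emph{the conjecture holds whenever the reduction has only ordinary double points}, and in that case~\eqref{eqn:pairing} is again a positive definite pairing on a lattice independent of $\ell$ (Corollary~\ref{cor:PL}). We do not prove the conjecture for every $X$. We show that it would follow if homological and numerical equivalence agreed, for a single $\ell$, on Andr\'e's motivated cycles over $\overline{\mathbf F}_p$ (Corollary~\ref{cor:general}).

Most of the paper is occupied by a substitute for the Riemann form of an abelian variety. In Section~\ref{sec:determinant} we use the Pfaffian of Frobenius to show that certain adelic intersection numbers of motivated classes are squares, up to a rational factor. In Section~\ref{sec:roots} we deduce that $x^2+\tau$ is such a square for every motivated intersection number $x$ and every rational $\tau>0$. This lets us halve an angle indefinitely, and in Section~\ref{sec:rational} we conclude that $x$ is rational and that the Hodge form on motivated classes is semidefinite. Semidefiniteness determines the weight spectral sequence only up to numerically trivial differentials. In Section~\ref{sec:monodromy} we eliminate these. The hard Lefschetz theorem on the \emph{generic} fiber disposes of the differentials that involve the components, which is why the components are unconstrained.

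The weight--monodromy conjecture is known in equal characteristic \cite{WeilII}, and in mixed characteristic in dimension at most two \cite{RZ,dJ}, where independence of $\ell$ is also known \cite{TSaito}. Scholze proved it for complete intersections in toric varieties \cite{Scholze}. Recent work treats special fibers that lift to characteristic zero with their logarithmic structures \cite{Nakkajima} and hyper-K\"ahler varieties \cite{IZ}.

Closest to our approach is that of M.~Saito \cite{MSaito}, who derives the conjecture from the Lefschetz and Hodge standard conjectures and the agreement of homological and numerical equivalence, for all strata and their products. He also treats some cases with simple Frobenius eigenvalues, for certain primes $\ell$. Ito uses the same kind of positivity for threefolds whose components have algebraic $H^2$ \cite{Ito3} and for $p$-adically uniformized varieties \cite{Ito}. We use no unproved standard conjecture. The Laplacian in Section~\ref{sec:monodromy} is that of Deligne and Saito, as presented in \cite{GNA}, and the choice of prime in Lemma~\ref{lem:clozel} is due to Clozel \cite{Clozel}. The arithmetic of quadratic forms was earlier applied to positivity in characteristic $p$ by Ancona \cite{Ancona}.

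\subsection*{Conventions}

Let $k=\overline{\mathbf F}_p$, with $p$ odd. A \emph{variety} over $k$ is smooth, projective, and equidimensional. Algebraic classes and ample classes have rational coefficients. We suppress Tate twists and pullbacks, and we write $L^{[r]}=L^r/r!$.

We put $\A=\Q\otimes\prod_{\ell\ne p}\Z_\ell$ and $H(X)=\Q\otimes\prod_{\ell\ne p}H^\ast(X,\Z_\ell)$. By Deligne \cite{WeilII}, the characteristic polynomial of Frobenius on $H^i(X,\Q_\ell)$ is rational, independent of $\ell$, and pure of weight $i$, and the hard Lefschetz theorem holds. By Gabber \cite{Gabber}, for almost all $\ell$ the group $H^\ast(X,\Z_\ell)$ is torsion free and satisfies hard Lefschetz. Thus $H(X)$ is a finite free $\A$-module satisfying the K\"unneth formula, Poincar\'e duality, and both Lefschetz theorems. Identities in $H(X)$ may be checked one prime at a time. The K\"unneth projectors are algebraic \cite{KM}. Two standard constructions of bundles and covers are recalled in Appendix~\ref{sec:appendix}.

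\section{Motivated classes}
\label{sec:motivated}

An ample class $L$ on a variety $X$ of dimension $d$ determines an action of $\mathfrak{sl}_2$ on $H(X)$, in which $H^a(X)$ has weight $a-d$. Let $\Lambda$ be the lowering operator and let $w=e^Le^{-\Lambda}e^L$. If $x$ is primitive of degree $d-r$ then $w(L^{[i]}x)=(-1)^iL^{[r-i]}x$. The operator $w$ is its own transpose, and on a product it is $w\otimes w$.

Following Andr\'e \cite{Andre}, we call a class \emph{motivated} if it is a rational combination of classes $A(wb)$, where $b$ is an algebraic class on a polarized variety and $A$ is an algebraic correspondence. Motivated classes are stable under external products and algebraic correspondences, so motivated correspondences can be composed, transposed, and applied to motivated classes. The correspondence $wLw$ is $w\otimes w$ applied to an algebraic class, and it equals $\pm\Lambda$ in each degree. Hence $\Lambda$, $w$, the Lefschetz projectors, and the inverses of the hard Lefschetz isomorphisms are motivated.

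The motivated classes on a point form a $\Q$-algebra $\M\subset\A$, which contains the trace of every motivated endomorphism. We set
\begin{equation*}
\Sigma=\{cy^2 : c\in\Q_{>0},\ y\in\M^\ast\}.
\end{equation*}
A motivated correspondence $\varphi$ is \emph{numerically trivial} if $\tr(\chi\varphi)=0$ for every motivated $\chi$ in the opposite direction. These correspondences form an ideal.

On $H^{2j}(X)$ we have the \emph{Hodge form} $\langle a,b\rangle=(-1)^j\int a\cdot wb$, and we write $q_L(a)=q(a)=\langle a,a\rangle$. It is multiplicative on external products of even classes. If $\varphi$ is a correspondence that raises degrees by $2c$, with transpose $\varphi^t$, then the Lefschetz trace formula gives~\eqref{eqn:trace} (compare \cite[\S3]{Kleiman68}):
\begin{equation} \label{eqn:trace}
q(\varphi)=\tr(\varphi^\dagger\varphi),\qquad\text{where}\quad\varphi^\dagger=(-1)^cw^{-1}\varphi^tw
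\end{equation}

We call a homogeneous algebraic class $z$ \emph{extremal} if $Lz=0$. If $z$ is the class of a cycle of dimension $j$, and $r=d-2j$, then for $v\in H^{2j}(X)$ and $c\in\A$ we have the following implication:
\begin{equation} \label{eqn:inverse}
L^{[r]}v=cz\quad\Longrightarrow\quad c\,q_L(z)=(-1)^j\textstyle\int vz
\end{equation}
Extremal classes are plentiful. If $h$ is the hyperplane class of $\PP^d$, then the image of the algebraic correspondence
\begin{equation*}
\theta:H(X)\to H(X\times\PP^d),\qquad\theta(a)=\sum_{i=0}^d(-L)^ia\,h^{d-i},
\end{equation*}
is killed by $L+h$.

\begin{lemma} \label{lem:theta}
Fix an even degree. If $a=L^ix$ has this degree and $x$ is primitive, then $q(\theta a)$ is a positive rational multiple of $q(a)$. There are rational numbers $\lambda_i$ such that
\begin{equation*}
\langle a,b\rangle=\sum_i\lambda_i\langle\theta L^ia,\theta L^ib\rangle
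\end{equation*}
for all $a$ and $b$ of this degree. In particular, $\M$ is spanned over $\Q$ by the numbers $q(z)$ with $z$ extremal.
\end{lemma}
\begin{proof}
Let $a_r$ be the isotypic component of $a$ of highest weight $r$. Since $\theta$ is a universal expression in $L$, we have $\langle\theta L^ia,\theta L^ib\rangle=\sum_rc_{i,r}\langle a_r,b_r\rangle$, with rational coefficients that can be computed on the representation $H(\PP^r)$. There the Hodge forms are positive definite and $\theta$ is injective. Hence $c_{i,r}>0$, unless $L^i$ kills the corresponding component, in which case $c_{i,r}=0$. This system is triangular and can be inverted.
\end{proof}

We will need to let the polarization vary. A \emph{frame} is a triple $(X,\Omega,z)$ in which $X$ is connected, $\Omega$ is the set of rational convex combinations of finitely many ample classes, and $z$ is extremal for all of them. We call a subset of $\M$ \emph{controlled} if there are finitely many frames $(X_i,\Omega_i,z_i)$ and a constant $c$ such that each of its elements has the form $\sum\lambda_iq_{L_i}(z_i)$, with $L_i\in\Omega_i$ and $\lambda_i\in\Q\cap[0,c]$. Sums and products of controlled sets are controlled, and so is $\{1\}$.

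\begin{lemma} \label{lem:merge}
Let $\mathscr B$ be controlled. There are a constant $c$ and frames $(X,\Omega,z_1),\dots,(X,\Omega,z_t)$, with the $z_i$ all of the same positive dimension, that have the following property. For each $b\in\mathscr B$ there is an $L\in\Omega$ such that, for every rational $\varepsilon\ge0$, we have $\varepsilon b=q_L(\sum u_iz_i)$ for some $u\in\Q^t$ with $|u|^2\le c\varepsilon$.
\end{lemma}
\begin{proof}
The plane blown up at eight points, symmetrically polarized, carries four orthogonal extremal classes $p_j$ with $q(p_j)=2$, namely differences of exceptional curves. Multiplying the frames that define $\mathscr B$ by copies of $p_1$, we arrange that their classes have the same dimension. We then replace each class $z$ by the four classes $z\otimes p_j$. Finally we place all of these on the product of the underlying varieties, using the class of a point in the other factors. The resulting classes are orthogonal. Each value of $q$ has been multiplied by a positive rational number, bounded away from zero as the polarizations vary, because $q(\pt)=1/\int L^{[d]}$. We conclude since every nonnegative rational number is a sum of four squares.
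\end{proof}

\section{The determinant of the vanishing cohomology}
\label{sec:determinant}

Let $X$ be a connected variety of dimension $2m+1\ge3$ and let $M$ be a very ample line bundle. For a smooth $D\in|M|$, let $V(D)\subset H^{2m}(D)$ be the orthogonal complement of $H^{2m}(X)$. It is the image of a motivated projector, and we write $\nu$ for its rank. A \emph{volume} on $D$ is a motivated generator $\delta$ of $\bigwedge^\nu V(D)\subset H(D^\nu)$, and its \emph{norm} is $\int\delta^2$.

In the next two statements we assume that some member of $|M|$ has a nondegenerate double point. Then the theory of Lefschetz pencils applies \cite[XVII, XVIII]{SGA7}: the monodromy group of $V$ is generated by reflections and acts irreducibly. For each $\ell$, it is either finite or open in the orthogonal group \cite[4.4.1]{WeilII}.

\begin{lemma} \label{lem:pfaffian}
Suppose that $|M|$ contains a divisor with simple normal crossings whose dual complex has nonzero rational cohomology in degree $2m$. Then $\nu\ge2$. If $\nu$ is even, then every dense open subset of $|M|$ contains a smooth divisor with a volume of positive rational norm.
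\end{lemma}
\begin{proof}
Fix $\ell$ and let $f$ be the universal family over $|M|$, whose total space is smooth. By weak Lefschetz, the perverse direct images below the middle are constant. The decomposition theorem \cite{BBD} therefore shows that $R^{2m}f_\ast\Q_\ell$ is the direct image of its restriction to the smooth locus of $f$. If the monodromy were finite, all of its stalks would be pure of weight $2m$. But the given divisor has cohomology of weight $0$ in degree $2m$. So the monodromy is infinite and open, and $\nu\ge2$.

Let $\nu$ be even. By Chebotarev's theorem, the given open set contains a smooth $D$, defined over a finite field, whose Frobenius $F$ on $V(D)(m)$ has neither $1$ nor $-1$ as an eigenvalue. The isometry $F$ and its inverse are induced by algebraic correspondences. Its characteristic polynomial is the quotient of those on $H^{2m}(D)(m)$ and $H^{2m}(X)(m)$, so it is rational and independent of $\ell$, with roots on the unit circle. The skew operator $F-F^{-1}$ defines a motivated class $\omega\in\bigwedge^2V(D)$. The norm of $\omega^{\wedge\nu/2}$ is a positive rational multiple of $\det(F-F^{-1})$. This determinant is rational, and it is the product of $|\alpha-\bar\alpha|^2>0$ over the conjugate pairs of eigenvalues.
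\end{proof}

\begin{proposition} \label{prop:transport}
Suppose that $\nu\ge2$. If one smooth member of $|M|$ has a volume, then every smooth member has a volume of the same norm.
\end{proposition}
\begin{proof}
Let $\delta$ be a volume on $D$. The members that are singular at a point of $D$ have codimension at least $2$ in $|M|$, so a general pencil through $D$ is Lefschetz. By passing through a general third member, it suffices to transport $\delta$ within a Lefschetz pencil. Let $b:B\to X$ be its base locus.

The local monodromies are reflections, so there is an even number of critical values. Let $C\to\PP^1$ be the double cover branched over them, and let $h\in H^2(C)$ be the pullback of $\mathcal O(1)$. Then $V$ extends to a lisse sheaf on $C$ with trivial determinant. Irreducibility over $\PP^1$ and $\nu\ge2$ give $H^0(C,V)=H^2(C,V)=0$.

Pull the pencil back to $C$ and blow up the double points of the total space. We obtain a semistable family $f:\mathscr X\to C$. Each singular fiber consists of the resolution of a nodal member and a smooth quadric $Q$ of dimension $2m$, meeting along a hyperplane section $Q_0$ of $Q$. For a small rational $\varepsilon>0$, the class $L=M+h-\varepsilon\sum[Q]$ is ample on $\mathscr X$.

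\textsc{Step 1.} The summand $V$. Fix $\ell$. The complex $\mathscr K=Rf_\ast\Q_\ell$ is self-dual. Let $A=\Lambda H^\ast(X,\Q_\ell)$, a complement to the kernel of $M$. The constant complex $A_C$ maps to $\mathscr K$, and the induced pairing is $(a,a')\mapsto\int_Xaa'(M+h)$. This is perfect, by hard Lefschetz and the nilpotence of $h$. The Gysin images of the powers of the hyperplane classes of the quadrics $Q$, with exponents $0,\dots,2m-1$, define a punctual complex $P\to\mathscr K$. The pairing is perfect on $P$ too, and $P$ is orthogonal to $A_C$. We claim that there is an orthogonal decomposition:
\begin{equation*}
\mathscr K=A_C\oplus P\oplus V[-2m]
\end{equation*}
By the decomposition theorem, the only possible further summands are punctual. A nodal member has total Betti number one less than that of $D$, and the reduced cohomology of $Q$ has dimension $2m+1$. The total Betti number of a singular fiber of $f$ therefore exceeds that of $D$ by at most $2m$, and $P$ accounts for all of this.

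At a critical value $s$, orthogonality to $P$ shows that $V_s$ restricts into the primitive line of $H^{2m}(Q)$, hence to zero on $Q_0$. The primitive class of $Q$, extended by zero, lies in $V_s$. Restriction to $Q$ is the orthogonal projection of $V_s$ onto this line.

\textsc{Step 2.} The action of $L$. We claim that $L:\mathscr K\to\mathscr K[2]$ preserves the summand $V[-2m]$, and that its trace there, in $H^2(C,\Q_\ell)=\Q_\ell$, is the $\ell$-component of an element $\kappa\in\M$. We treat the terms of $L$ separately. The assertion is clear for $h$. The class $[Q]$ acts on $V$ through the Gysin image of the primitive class, which is orthogonal to $A_C$ and $P$. Its trace is $1$ by Step~1.

The class $M$ kills $P$. It maps $A$ into the sum of $A$ and the classes on $X$ of degree $j\ge2m+2$, and these have no component in $V$ because $H^{j-2m}(C,V)=0$. So $M$ preserves $A_C\oplus P$, and by duality it preserves $V[-2m]$.

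To compute its trace, observe that $M-h$ is the class of $B\times C\subset\mathscr X$. It therefore acts as $r^tr$, where $r:\mathscr K\to H^\ast(B)_C$ is the restriction. Write $e_A$ and $e_V$ for the projectors onto $A_C$ and $V[-2m]$. Since $r$ kills $P$, the trace of $r^tr$ on $V$ equals the trace of the following endomorphism of the constant complex $H^\ast(B)_C$:
\begin{equation*}
re_Vr^t=rr^t-re_Ar^t=(M-h)-b^\ast(G-hG^2)b_\ast
\end{equation*}
Here $G$ is the motivated operator on $H(X)$ that inverts $M:A\to MH(X)$ and kills $\ker\Lambda$. The trace is $h$ times the alternating trace of $b^\ast G^2b_\ast-1$ on $H^\ast(B)$. This proves the claim.

\textsc{Step 3.} The transport. Let $\mathscr Y_0$ be the $\nu$-fold fiber power of $\mathscr X$ over $C$, and let $L_0$ be the sum of the pullbacks of $L$. The volume $\delta$ extends to a section of $\bigwedge^\nu V$ over $C$. By Step~1 and the K\"unneth formula, this section gives a class $\xi\in H^{2m\nu}(\mathscr Y_0,\Q_\ell)$. An endomorphism of $V$ acts on $\bigwedge^\nu V$, as a derivation, by its trace. So Step~2 says that $L_0\xi$ is $\kappa\xi$ times the class of a fiber.

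The singularities of $\mathscr Y_0$ are toroidal, so it has a resolution $\mathscr Y$ that is the blowup of an ideal supported on the singular locus \cite{KKMS}. Subtracting a small multiple of the exceptional divisor from $L_0$ gives an ample class $L_1$ on $\mathscr Y$. At a singular point of $\mathscr Y_0$, some coordinate lies in a quadric $Q_0$. By Step~1, the class $\xi$ therefore vanishes on every exceptional component. If $\iota:D^\nu\to\mathscr Y$ is the inclusion of the fiber, we obtain
\begin{equation*}
L_1\xi=\kappa\,\iota_\ast\delta.
\end{equation*}
As $\dim\mathscr Y=2m\nu+1$, hard Lefschetz shows that $\xi$ is the $\ell$-component of the motivated class $\kappa L_1^{-1}\iota_\ast\delta$. This holds for every $\ell$. The restriction of that class to another smooth fiber is the required volume.
\end{proof}

Now let $Z\subset X$ be smooth and connected of dimension $m$. We define an element of $\M$ by~\eqref{eqn:s}:
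\begin{equation} \label{eqn:s}
s(Z)=\int_Z\frac{c(N_{Z/X})}{1+M}-\int_X[Z]\cdot M^{-1}[Z]
\end{equation}
If $Z$ lies on a smooth $D\in|M|$, then $s(Z)$ is the square of the projection $Z_{\rm van}$ of $[Z]$ to $V(D)$.

\begin{proposition} \label{prop:square}
Suppose that $M=M_0\otimes B^{2m+5}$, with $B$ very ample. Let $Z$ and $Z'$ be smooth and connected of dimension $m$, and assume that $M_0$, $I_Z\otimes M_0$, and $I_{Z'}\otimes M_0$ are globally generated. Then $s(Z)$ and $s(Z')$ are units of $\M$, and $s(Z)/s(Z')\in\Sigma$.
\end{proposition}
\begin{proof}
We may assume that $\nu$ is odd. If it is not, we blow up a point outside $Z\cup Z'$ and subtract twice the exceptional divisor from $M$. This leaves $s(Z)$ and $s(Z')$ unchanged, and a count of Euler characteristics shows that it lowers $\nu$ by one.

In either case, let $\tilde X$ be the blowup along $Z$, with exceptional divisor $E$. Then $M-E-(2m+2)B$ is very ample. A general member of it, together with $2m+2$ general members of $|B|$, is a divisor with simple normal crossings. Its dual complex has dimension $2m$ and contains the boundary of a $(2m+1)$-simplex. Using singular quadrics in $|2B|$, we also find members of $|M|$ and of $|M-E|$ with nondegenerate double points. Thus Lemma~\ref{lem:pfaffian} applies to $(\tilde X,M-E)$.

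A general $D\in|M|$ containing $Z$ is smooth, since $N_{Z/X}^\vee\otimes M$ is globally generated of rank $m+1>\dim Z$. Its blowup $\tilde D$ along $Z$ is a general member of $|M-E|$. Let $H_{\rm exc}$ be the orthogonal complement of $H^{2m}(D)$ in $H^{2m}(\tilde D)$. By the blowup formula, $H^{2m}(\tilde X)$ restricts isomorphically onto the orthogonal sum
\begin{equation*}
H^{2m}(X)\oplus H_{\rm exc}\oplus\A Z_{\rm van},
\end{equation*}
with $E^m$ mapping to $\pm Z_{\rm van}$ modulo the first two terms. Therefore $V(D)=V(\tilde D)\oplus\A Z_{\rm van}$. If $\PP^m$ is a fiber of $E$, then the motivated class $(M-E)^{-1}[\PP^m]$ restricts to $\pm Z_{\rm van}/s(Z)$. Its square is $1/s(Z)$, so $s(Z)\in\M^\ast$.

The rank of $V(\tilde D)$ is even, so we can choose $D$ in such a way that $\tilde D$ has a volume of positive rational norm. Its wedge product with $Z_{\rm van}$ is a volume on $D$ with norm in $\Q_{>0}\,s(Z)$. We do the same for $Z'$. By Proposition~\ref{prop:transport}, we obtain two volumes $\delta$ and $\delta'$ on a single divisor, with norms in $\Q_{>0}\,s(Z)$ and $\Q_{>0}\,s(Z')$. Then $\delta=y\delta'$ with $y=\int\delta\delta'/\int\delta'^2\in\M$, and the ratio of the norms is $y^2$.
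\end{proof}

\section{Square roots}
\label{sec:roots}

We first apply Proposition~\ref{prop:square} to subvarieties whose classes are close to a power of the polarization.

\begin{proposition} \label{prop:small}
If $\mathscr B$ is controlled, there is an $\varepsilon_0>0$ such that $1-\varepsilon b\in\Sigma$ for all $b\in\mathscr B$ and all rational $\varepsilon\in[0,\varepsilon_0]$.
\end{proposition}
\begin{proof}
Take $(X,\Omega,z_i)$ from Lemma~\ref{lem:merge}. Let $d=\dim X$, let $2m=d+r$ be the degree of the $z_i$, and write $z_u=\sum u_iz_i$. The variety $X'=X\times\PP^1\times\PP^r$ has dimension $2m+1$. Let $h$ and $h'$ be the two hyperplane classes, and put $L'=L+h+h'$ for $L\in\Omega$. If $(L+h)^{r+1}v=z_uh$, then $L'^{-1}(z_uh)=\sum_{i=0}^r(-h')^i(L+h)^{r-i}v$. With~\eqref{eqn:inverse}, this gives the first of the following formulas; the second holds because $z_u$ is extremal of positive dimension.
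\begin{equation} \label{eqn:zh}
(-1)^m\int z_uh\cdot L'^{-1}(z_uh)=\frac{q_L(z_u)}{(r+1)!},\qquad\int z_uh\,L'^m=0
\end{equation}

By Lemma~\ref{lem:bundles}, there are bundles $\mathscr E_i^\pm$ on $X'$ with $\ch\mathscr E_i^\pm=e_0\pm nz_i$. We may assume that their total rank $e$ exceeds $m+1$. Choose an ample line bundle $H$ such that all $\mathscr E_i^\pm\otimes H$ are globally generated. Choose $\kappa\in\Q_{>0}$ such that $\kappa L'\pm u_ih-H$ is ample for all $L\in\Omega$ and $|u|\le1$. We also fix a rational $\mu>2e\kappa$, to be specified below.

Now let $L\in\Omega$ and $u\in\Q^t$ be given, with $|u|\le1$. Apply Lemma~\ref{lem:covers} to the classes $\kappa L'\pm u_ih-H$, $\kappa L'-H$, and $(\mu-2e\kappa)L'$. We obtain a finite cover $\pi:X''\to X'$ and a very ample $B$ such that each of these classes is represented by a globally generated line bundle times $B^{2m+5}$. On $X''$ we may therefore form $\mathscr E=\bigoplus\mathscr E_i^\pm(\kappa L'\pm u_ih)$. Since $h^2=0$, its Chern character is
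\begin{equation*}
\ch\mathscr E=\exp(\kappa L')\,(e+2nz_uh).
\end{equation*}
Let $\mathscr E'$ be the analogous bundle for $u=0$. Let $M$ be the product of $\det\mathscr E$, $\det\mathscr E'$, and the representative of $(\mu-2e\kappa)L'$. Its class is $\mu L'$.

Let $Z$ be the locus where $e-m$ general sections of $\mathscr E$ are dependent. As $\mathscr E\otimes B^{-1}$ is globally generated, $\mathscr E$ is ample and its sections generate its $1$-jets. The next degeneracy locus has codimension $2m+4$, so it is empty. Hence $Z$ is smooth of dimension $m$, and it is connected \cite{FL}. The sheaf $I_Z\otimes\det\mathscr E$ is a quotient of $\bigwedge^m\mathscr E$, so it is globally generated. We define $Z'$ from $\mathscr E'$ in the same way. The hypotheses of Proposition~\ref{prop:square} are satisfied.

We have $[Z]=c_{m+1}(\mathscr E)=\alpha L'^{m+1}+\beta z_uh$, with rational constants $\alpha>0$ and $\beta\ne0$. The first term of~\eqref{eqn:s} is the degree of a universal polynomial in $M$ and the Chern classes of $\mathscr E$, whose leading term in $M$ is $(-M)^mc_{m+1}(\mathscr E)$. By~\eqref{eqn:zh}, the class $z_uh$ does not contribute to it. We find that
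\begin{equation*}
(-1)^ms(Z)=\deg\pi\cdot\Bigl(c\int_{X'}L'^{2m+1}-c'q_L(z_u)\Bigr),
\end{equation*}
where $c$ and $c'$ are rational and independent of $L$ and $u$. We have $c'>0$, and we choose $\mu$ so large that $c>0$. The same formula with $u=0$ gives $s(Z')$. Proposition~\ref{prop:square} now shows that
\begin{equation*}
1-\frac{c'}{c\int L'^{2m+1}}\,q_L(z_u)\in\Sigma.
\end{equation*}
Since $\int L'^{2m+1}$ is bounded on $\Omega$, Lemma~\ref{lem:merge} completes the proof.
\end{proof}

\subsection{Eigenlines}

An \emph{eigenline} consists of a connected variety $X$ of dimension $d$, an ample class $L$, an integer $r\ge1$, algebraic classes $\zeta\in H^{2r}(X)$ and $z\in H^{d+r}(X)$, and a class $v\in H^{d-r}(X)$, subject to~\eqref{eqn:eigenline} for some $a\in\Q_{>0}$ and $x\in\A$:
\begin{equation} \label{eqn:eigenline}
L^{[r]}v=az,\qquad\zeta v=xz,\qquad Lz=\zeta z=0
\end{equation}
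We can always rescale $z$ to make $a=1$.

\begin{example} \label{ex:square}
Let $z_1$ be extremal of dimension $j>0$ on a connected variety $X_1$ of dimension $d_1$, and write $z_1=L_1^{[d_1-2j]}v_1$. On $X_1\times X_1$, put
\begin{equation*}
\zeta=z_1\otimes z_1,\qquad v=v_1\otimes1+1\otimes v_1,\qquad z=z_1\otimes\pt+\pt\otimes z_1.
\end{equation*}
This is an eigenline, with $a=\int L_1^{[d_1]}$, $x=(-1)^jq(z_1)$, and $\int vz=2x$.
\end{example}

The next construction turns $\zeta$ into a variation of the polarization. Choose $\mathscr E^\pm$ with $\ch\mathscr E^\pm=e\pm n\zeta$ and $e>r$. Let $Y=\PP(\mathscr E^+)\times_X\PP(\mathscr E^-)$, with tautological classes $\xi_\pm$. For a small rational $\eta>0$, the classes
\begin{equation*}
L_s=L+\eta(1+s)\xi_++\eta(1-s)\xi_-,\qquad|s|\le1/2,
\end{equation*}
are ample. They kill $z'=z(\xi_+\xi_-)^{e-1}$, and $\int_Yvz'=\int_Xvz$. With $r'=r+2e-2$, we have~\eqref{eqn:bundle}:
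\begin{equation} \label{eqn:bundle}
L_s^{[r']}v=P(s)\bigl(a+g(s)x\bigr)z'
\end{equation}
Here $P(s)$ is a positive rational multiple of $(1-s^2)^{e-1}$, and $g(s)$ is a nonzero rational multiple of $(1+s)^r-(1-s)^r$. Neither depends on $L$. Indeed, $L^{r+1}$, $L\zeta$, and $\zeta^2$ kill $v$, and modulo $\zeta^2$ we have $\xi_\pm^e=\pm c\,\zeta\xi_\pm^{e-r}$ with $c\ne0$. So the only monomials that contribute are $(\xi_+\xi_-)^{e-1}$ times $L^r$, $\xi_+^r$, or $\xi_-^r$.

\begin{lemma} \label{lem:signs}
Let $(X,\Omega,z)$ be a frame and let $y_1,\dots,y_t\in\M$. There is an $\varepsilon_0>0$ such that $1+q_L(z)\sum\varepsilon_iy_i\in\Sigma$ for all $L\in\Omega$ and all rational $\varepsilon_i$ with $|\varepsilon_i|\le\varepsilon_0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:theta}, we can write $y_i=y_i^+-y_i^-$ with the $y_i^\pm$ in a controlled set. By Lemma~\ref{lem:merge}, we have $\sum(y_i^++y_i^-)=q(z_0)$ for an extremal $z_0$ of positive dimension. Put $\beta_L=q_L(z)q(z_0)$.

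Apply Example~\ref{ex:square} to $z\otimes z_0$, and then form $Y$. The same $Y$, $\eta$, and $z'$ serve for all $L\in\Omega$, so the classes $L_s$ and $z'$ form a frame. By~\eqref{eqn:inverse} and~\eqref{eqn:bundle},
\begin{equation*}
P(s)\bigl(a_L\pm g(s)\beta_L\bigr)\,q_{L_s}(z')=2\beta_L,
\end{equation*}
where $a_L$ is rational and bounded above and away from zero. Take a small rational $s\ne0$, of the sign for which $\varepsilon_L=\mp g(s)/a_L$ is positive. For $|\varepsilon_i|\le\varepsilon_L$, we set
\begin{equation*}
b=\varepsilon_L\beta_L,\qquad b'=\tfrac12\varepsilon_La_LP(s)\,q_{L_s}(z'),\qquad c=b+q_L(z)\sum\varepsilon_iy_i.
\end{equation*}
Then $(1-b)(1+b')=1$. The elements $b$, $b'$, and $c$ all lie in $|s|\mathscr B$, for a controlled set $\mathscr B$ that does not depend on $s$. By Proposition~\ref{prop:small}, we can fix $s$ so small that $1-b$, $1-b-c$, and $1-c^2(1+b')^2$ always lie in $\Sigma$. The identity
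\begin{equation*}
(1-b+c)(1-b-c)=(1-b)^2\bigl(1-c^2(1+b')^2\bigr)
\end{equation*}
shows that $1-b+c\in\Sigma$. We take $\varepsilon_0=\inf_L\varepsilon_L$.
\end{proof}

\subsection{Amplification}

So far we have only reached elements close to $1$. We go further by passing to a high power of $Y$.

\begin{lemma} \label{lem:amplify}
Suppose given an eigenline with $a=1$, and a real number $\tau_0>0$. There are an integer $n$, a $\PP^1$-bundle $Y_\ast$ over $Y^n$, and an algebraic class $z_\ast$ on $Y_\ast$ with the following properties. For $v_\ast=v^{\otimes n}$, the number $\int v_\ast z_\ast$ is a nonzero rational multiple of $(\int vz)^n$. For $R=nr'$, there are ample classes $\lambda_1,\dots,\lambda_R,\lambda,\lambda'$ that kill $z_\ast$, and polynomials $\Phi,\Phi'\in\Q[T]$, such that
\begin{equation*}
\lambda_1\cdots\lambda_R\,\lambda\,v_\ast=\Phi(x^2)z_\ast,\qquad\lambda_1\cdots\lambda_R\,\lambda'\,v_\ast=\Phi'(x^2)z_\ast,\qquad\Phi(-\tau_0)>0>\Phi'(-\tau_0).
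\end{equation*}
\end{lemma}
\begin{proof}
On $Y^n$, write $\Theta+s\Gamma$ for the sum of the pullbacks of $L_s$. Choose an integer $c>0$ with $c\Gamma$ integral. Let $Y_\ast=\PP(\mathcal O(c\Gamma)\oplus\mathcal O(-c\Gamma))$, and let $ct$ be its tautological class. Then $t^2=\Gamma^2$, and $\Theta+bt$ is ample for $0<b\le1/2$. These classes kill $z_\ast=t\,z'^{\otimes n}$. Expanding in powers of $t$ and using~\eqref{eqn:bundle}, we find
\begin{equation} \label{eqn:integral}
(\Theta+bt)^{[R+1]}v_\ast=\frac12\int_{-b}^bP(s)^n\bigl(1+g(s)x\bigr)^n\,ds\cdot z_\ast.
\end{equation}
Since $P$ is even and $g$ is odd, the integral is a polynomial in $b$ and $x^2$ with rational coefficients. Comparing coefficients of $b$ attaches a polynomial in $x^2$, multilinearly, to every product of $R+1$ linear combinations of $\Theta$ and $t$.

Substitute $\sqrt{-\tau_0}$ for $x$ and $\beta/n$ for $b$. As $n\to\infty$, the right side of~\eqref{eqn:integral}, multiplied by $nP(0)^{-n}$, has coefficient tending to $\sin(\omega\beta)/\omega$, where $\omega=g'(0)\sqrt{\tau_0}\ne0$. This takes both signs. So for large $n$ there are two ample classes whose $(R+1)$-st powers give polynomials of opposite signs at $-\tau_0$. Replace one class by the other, one factor at a time. At some step the value passes from positive to nonpositive. If it becomes zero, we subtract from the new factor a small multiple of the old one.
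\end{proof}

\begin{proposition} \label{prop:pythagoras}
For every $x\in\M$ and every rational $\tau>0$, we have $x^2+\tau\in\Sigma$.
\end{proposition}
\begin{proof}
We first realize $x$ on an eigenline with $a=1$ and $\int vz\in\M^\ast$. Write $x=x_1-x_2$ with the $x_i$ in a controlled set. For a small rational $\varepsilon>0$, the elements $1+\varepsilon x_i$ are units, by Lemma~\ref{lem:signs} applied to a point. They have the form $q(z_i)$ by Lemma~\ref{lem:merge}. Take the two eigenlines given by Example~\ref{ex:square}, rescaled so that $a=1$, and form their external product. A suitable rational combination of $\zeta_1\otimes L_2^{[r_2]}$ and $L_1^{[r_1]}\otimes\zeta_2$ has the eigenvalue $(q(z_1)-q(z_2))/\varepsilon=x$ on it.

Fix a real $\tau_0>0$ and apply Lemma~\ref{lem:amplify}. Let $j$ be the dimension of $z_\ast$, so that $\dim Y_\ast=2j+1+R$. The class $z_\ast$ is a rational combination of disjoint smooth subvarieties \cite{Kleiman69}. These lie on a smooth complete intersection $Y'$ of high multiples of $\lambda_1,\dots,\lambda_R$, because $\dim Y'>2j$ \cite{KA}. Let $z''$ be the resulting class on $Y'$. By weak Lefschetz, $\lambda$ and $\lambda'$ kill $z''$, so the segment joining them defines a frame with $z''$. For the same reason, they send $v_\ast|_{Y'}$ to $\Phi(x^2)z''$ and $\Phi'(x^2)z''$, up to a common rational factor. By~\eqref{eqn:inverse}, there is a unit $u\in\M^\ast$ such that
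\begin{equation*}
\bigl(\sigma\Phi+(1-\sigma)\Phi'\bigr)(x^2)\cdot q_{\sigma\lambda+(1-\sigma)\lambda'}(z'')=u\qquad\text{for all }\sigma\in\Q\cap[0,1].
\end{equation*}

For rational $\tau$ near $\tau_0$, there is a rational $\sigma\in[0,1]$ with $\sigma\Phi+(1-\sigma)\Phi'=(T+\tau)\Psi_\tau$. The polynomials $\Psi_\tau\in\Q[T]$ have bounded degrees and bounded coefficients. Thus $x^2+\tau$ is a unit, and
\begin{equation*}
\frac{x^2+\tau'}{x^2+\tau}=1+(\tau'-\tau)\,u^{-1}\Psi_\tau(x^2)\,q_{\sigma\lambda+(1-\sigma)\lambda'}(z'').
\end{equation*}
By Lemma~\ref{lem:signs}, applied to the elements $u^{-1}x^{2i}$, this lies in $\Sigma$ for all rational $\tau$ and $\tau'$ in a neighborhood of $\tau_0$. Since $\tau_0$ was an arbitrary positive \emph{real} number, the class of $x^2+\tau$ in $\M^\ast/\Sigma$ is independent of $\tau$. It is trivial for large $\tau$, again by Lemma~\ref{lem:signs}.
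\end{proof}

\section{Rationality and positivity}
\label{sec:rational}

\begin{proposition} \label{prop:rational}
We have $\M=\Q$.
\end{proposition}
\begin{proof}
Choose an integer $\tau>0$ such that $p$ is inert in $\Q(\iota)$, where $\iota=\sqrt{-\tau}$. Let $T$ be the torus of elements of norm one. For $x\in\M$, Proposition~\ref{prop:pythagoras} allows us to define
\begin{equation*}
\gamma(x)=\frac{x+\iota}{x-\iota}\in T(\M).
\end{equation*}

We claim that $\gamma(x)\in T(\Q)\,\gamma(x')^2$ for some $x'\in\M$. Write $x^2+\tau=cy^2$ with $c\in\Q_{>0}$ and $y\in\M^\ast$. Then $c$ is a local norm from $\Q(\iota)$ at infinity and at every $\ell\ne p$. By Hilbert reciprocity and the Hasse principle, it is the norm of some $\mu=\mu_1+\mu_2\iota\in\Q(\iota)$. The solutions $\mu$ are dense in a real ellipse, so we can take $\mu_2/\mu_1$ so small that $\mu_1+\mu_2x$ is a unit (Lemma~\ref{lem:signs}). The element
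\begin{equation*}
\alpha+\beta\iota=\frac{\mu(x+\iota)}{cy}
\end{equation*}
has norm one, and its square is $(\mu/\bar\mu)\gamma(x)$. As $\beta=(\mu_1+\mu_2x)/(cy)$ is a unit, it equals $\gamma(x')$ for $x'=(1+\alpha)/\beta$. This proves the claim. Iterating, we see that $\gamma(x)$ lies in the group
\begin{equation*}
G=\bigcap_{n\ge1}T(\Q)\,T(\A)^{2^n}.
\end{equation*}

Let $U=\prod_{\ell\ne p}U_\ell$ be the maximal compact subgroup of $T(\A)$. The group $T(\A)/T(\Q)U$ is finite, say of order $h$. Since $p$ is inert, $T(\Q)\cap U$ consists of roots of unity, so it is killed by $12$. Given $\gamma\in G$, write $\gamma^h=\gamma_0u$ with $\gamma_0\in T(\Q)$ and $u\in U$. Then $u\in(T(\Q)\cap U)\,U^{2^n}$ for all $n$. The group $U_2$ has a pro-$2$ subgroup of index $1$ or $3$, so the component of $u$ at the prime $2$ satisfies
\begin{equation} \label{eqn:two}
u_2^{36}=1.
\end{equation}

Let $F$ be the image of $\M$ in $\Q_2$. By~\eqref{eqn:two}, we have $\gamma(x)^{36h}\in T(\Q)$ for all $x\in F$. So $F$ is a field algebraic over $\Q$. If it had two distinct embeddings $\sigma$ and $\sigma'$ in $\overline\Q$, then the Zariski dense set of pairs $(\sigma x,\sigma'x)$ would satisfy the nontrivial equation $\gamma(\sigma x)^{36h}=\gamma(\sigma'x)^{36h}$. Hence $F=\Q$.

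It remains to show that an element $x\in\M$ with $x_2=0$ vanishes at every $\ell\ne p$. Choose $\tau$ so that, in addition, $\ell$ splits, and view $\iota$ as an element of $\Q_\ell$. For $r\in\Q$, the element $\gamma=\gamma(x+r)/\gamma(r)$ of $G$ has trivial component at $2$. By~\eqref{eqn:two}, the corresponding $\gamma_0$ is a root of unity, so $\gamma^h\in U$. Therefore
\begin{equation*}
\frac{(x_\ell+r+\iota)(r-\iota)}{(x_\ell+r-\iota)(r+\iota)}
\end{equation*}
is an $\ell$-adic unit for every $r\in\Q$. Letting $r$ tend to $-\iota$ in $\Q_\ell$ gives $x_\ell=0$.
\end{proof}

\begin{proposition} \label{prop:positive}
We have $q(u)\ge0$ for every motivated class $u$. A motivated correspondence $\varphi$ with $\tr(\varphi^\dagger\varphi)=0$ is numerically trivial.
\end{proposition}
\begin{proof}
Suppose first that $z_1$ is extremal on a connected variety $X_1$ and that $q(z_1)<0$. Its dimension $j$ must be positive. Choose an extremal $z_2$ of dimension $j$ with $q(z_2)>0$, for example $p_1^{\otimes j}$ from Lemma~\ref{lem:merge}. Write $z_i=L_i^{[r_i]}v_i$, and put $a_i=\int L_i^{[d_i]}$ and $n_i=\int v_iz_i$. Then $\tau=-n_1n_2/(a_1a_2)$ is a positive rational number. Fix $\ell$, extend the coefficients to $\overline\Q_\ell$, and put $x=\sqrt{-\tau}$ and $c=xa_2/n_2$. On $X_1\times X_2$, the classes
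\begin{equation*}
\zeta=z_1\otimes z_2,\qquad v=v_1\otimes1+c\,(1\otimes v_2),\qquad z=a_2\,z_1\otimes\pt+ca_1\,\pt\otimes z_2
\end{equation*}
satisfy~\eqref{eqn:eigenline} with $a=1$. The identities in Lemma~\ref{lem:amplify} use only~\eqref{eqn:eigenline} and the algebraicity of $\zeta$. We take $\tau_0=\tau$, and we choose a convex combination of $\lambda$ and $\lambda'$ whose polynomial vanishes at $-\tau$. We obtain a product of $R+1$ ample classes that kills the nonzero class $v_\ast$, of degree $\dim Y_\ast-R-1$. This contradicts the weak and hard Lefschetz theorems. So $q\ge0$ on extremal classes.

Now let $u$ be motivated on $X$. Its Lefschetz components are motivated and orthogonal, so by Lemma~\ref{lem:theta} it suffices to show that $q(\theta u)\ge0$. The same lemma lets us write $\theta u=\langle A,b\rangle$, where the notation is as follows. The space $H'$ is an orthogonal sum of even cohomology groups of polarized varieties. The classes $b\in H'$ and $A\in H(X\times\PP^d)\otimes H'$ are algebraic and killed by each of the polarizations, and the bracket is contraction along $H'$. By adding the cohomology of a point to $H'$, we arrange that $q(b)>0$.

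In $H(X\times\PP^d)\otimes H'^{\otimes n}$, form the sum of the $n$ tensors obtained from $b^{\otimes n}$ by replacing one factor with $A$. It is an orthogonal sum of extremal classes, so
\begin{equation*}
n\,q(A)\,q(b)^{n-1}+n(n-1)\,q(\theta u)\,q(b)^{n-2}\ge0.
\end{equation*}
Letting $n$ grow gives $q(\theta u)\ge0$. The last assertion follows from~\eqref{eqn:trace} and the Cauchy--Schwarz inequality.
\end{proof}

\section{The monodromy pairing}
\label{sec:monodromy}

Let $K$ be a finite extension of $\Q_p$. Let $\mathscr X$ be projective and strictly semistable over $\mathcal O_K$, with generic fiber $X$ of dimension $n$, and let $L$ be a relatively ample class. Write $S_i$ for the disjoint union of the intersections of $i+1$ components of the special fiber, base changed to $k$. Let $\rho:H(S_i)\to H(S_{i+1})$ be the alternating sum of restrictions and let $\gamma$ be its transpose.

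We recall the weight spectral sequence \cite{RZ,TSaito} in a form suited to our purpose. Its initial term is the cohomology of a variety of pure dimension $n$:
\begin{equation*}
E=H(S)=\bigoplus_{i\ge0}H(S_i)\otimes H(\PP^i),\qquad S=\coprod_{i\ge0}S_i\times\PP^i
\end{equation*}
The monodromy operator is the hyperplane class $N$. After adjusting the summands by signs, the differential is
\begin{equation*}
d_1(x\otimes N^j)=\rho x\otimes N^{j+1}+\gamma x\otimes N^j.
\end{equation*}
It is an algebraic correspondence of degree $2$ on $S$, equal to its transpose, and it commutes with $L$ and $N$. The operators $L$ and $N$ generate an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$, in which $d_1$ has weight $(1,1)$. The spectral sequence degenerates at $E_2$, and the cohomology of $(E_\ell,d_1)$ in weight $(i-n,-j)$ is $\gr^W_{i+j}H^i(X_{\overline K},\Q_\ell)$. By hard Lefschetz on $X$ and a comparison of Frobenius weights, this cohomology satisfies hard Lefschetz for $L$.

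For $i\le n$ and $j\ge0$, the \emph{monodromy pairing} on $\gr^W_{i+j}H^i$ is $(x,y)\mapsto\int_Sx\,L^{n-i}N^jy$. The \emph{primitive part} of this group is $\ker L^{n-i+1}\cap\ker N^{j+1}$. By a \emph{motive} we mean the image of a motivated projector. We call a perfect pairing on a motive a \emph{polarization} if, for every motivated endomorphism $\varphi$ with adjoint $\varphi'$, the number $\tr(\varphi'\varphi)$ is rational and nonnegative, and vanishes only for numerically trivial $\varphi$.

\begin{theorem} \label{thm:main}
Assume that there is a prime $\ell_0\ne p$ such that every numerically trivial motivated correspondence from $S_i$ to $S_j$, with $i,j\ge1$, is zero on $\ell_0$-adic cohomology. Then the following hold for every $\ell\ne p$.
\begin{enumerate}[label=(\roman*)]
\item The maps~\eqref{eqn:wm} are isomorphisms.
\item The characteristic polynomial of Frobenius on $\gr^W_jH^i(X_{\overline K},\Q_\ell)$ and the local $L$-factor of $H^i(X_{\overline K},\Q_\ell)$ have rational coefficients and are independent of $\ell$.
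\item There is a motive $E^0\subset E$, stable under $\mathfrak{sl}_2\times\mathfrak{sl}_2$ and independent of $\ell$, whose $\ell$-adic component is $\gr^WH^\ast(X_{\overline K},\Q_\ell)$. The monodromy pairings polarize its primitive parts.
\end{enumerate}
\end{theorem}
\begin{proof}
Polarize $S$ by $L+N$. Then $d_1^\dagger=-w^{-1}d_1w$. We set $\Delta=d_1d_1^\dagger+d_1^\dagger d_1$.

\textsc{Step 1.} The motive $E^0$. Under $\mathfrak{sl}_2\times\mathfrak{sl}_2$, the operator $d_1$ generates a quotient of the tensor product of the two standard representations, and this contains $d_1^\dagger$. The symmetric square of that tensor product is the sum of a trivial representation and the irreducible representation generated by the square of a highest weight vector. Since $d_1^2=0$, the anticommutator $\Delta$ is invariant. It also commutes with $d_1$ and $d_1^\dagger$.

By Proposition~\ref{prop:rational}, the characteristic polynomial of $\Delta$ is rational. So the projector $e$ onto the generalized kernel $E^0$ of $\Delta$ is a rational polynomial in $\Delta$. It is motivated, and $e=e^\dagger=e^t$. The complement of $E^0$ is acyclic, because $\Delta$ is invertible there and homotopic to zero. On $E^0$, we have
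\begin{equation*}
2\tr\bigl((d_1e)^\dagger d_1e\bigr)=\tr(\Delta e)=0.
\end{equation*}
By Proposition~\ref{prop:positive}, the restriction of $d_1$ to $E^0$ is numerically trivial.

Since $e$ commutes with the second copy of $\mathfrak{sl}_2$, we have $E^0=\bigoplus P_i\otimes H(\PP^i)$, for motives $P_i\subset H(S_i)$ that are stable under $L$ and $\Lambda$. The maps $\rho$ and $\gamma$ between the $P_i$ are numerically trivial.

\textsc{Step 2.} The vanishing of $d_1$ on $E^0_{\ell_0}$. In this step all coefficients are in $\Q_{\ell_0}$. By hypothesis, $\rho$ and $\gamma$ vanish between the $P_i$ with $i\ge1$. Only $\rho:P_0\to P_1$ and $\gamma:P_1\to P_0$ remain. The hypothesis does not apply to them, but it does apply to $\rho\Lambda\gamma:P_1\to P_1$, so
\begin{equation} \label{eqn:rlg}
\rho\Lambda\gamma=0.
\end{equation}
As a graded module over $L$, the cohomology of $E^0$ has $\ker\gamma$ and $\ker\rho/\image\gamma$ as direct summands. Both therefore satisfy hard Lefschetz, and so does $P_1/\ker\gamma$.

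Suppose that $\gamma\ne0$. Let $-r\le0$ be the lowest $L$-weight of $P_1/\ker\gamma$, and let $u$ be a nonzero element of that weight. Then $L^r\gamma u\ne0$ and $L^{r+1}\gamma u=0$, and all weights of $\image\gamma$ are at least $1-r$. The class $x=\Lambda\gamma u$ has weight $-r-1$, and it lies in $\ker\rho$ by~\eqref{eqn:rlg}. The commutation relations give
\begin{equation*}
L^{r+1}x=(r+1)L^r\gamma u.
\end{equation*}
So $x\ne0$, and its weight shows that $x\notin\image\gamma$. On the other hand, $L^{r+1}x\in\image\gamma$. This contradicts hard Lefschetz for $\ker\rho/\image\gamma$. Hence $\gamma=0$, and $\rho=0$ by duality.

\textsc{Step 3.} The other primes. By Step~2, the rank of $E^0$ is the total $\ell_0$-adic Betti number of $X$. As $K$ has characteristic zero, this is also the total $\ell$-adic Betti number for every $\ell$. So $d_1$ vanishes on every $E^0_\ell$, and $E^0_\ell=\gr^WH^\ast(X_{\overline K},\Q_\ell)$. Since $E^0$ is stable under $\mathfrak{sl}_2\times\mathfrak{sl}_2$, we obtain (i).

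Frobenius acts on $E$ by an algebraic correspondence. It commutes with $d_1$ and scales $L$ and $N$ by inverse factors, so it commutes with $d_1^\dagger$ and with $e$. The traces of its powers on the weight spaces of $E^0$, and on their intersections with $\ker N$, lie in $\M=\Q$. By (i), forming $\ker N$ commutes with $\gr^W$. This gives (ii).

On a primitive part, the monodromy pairing is a nonzero rational multiple of $\int x\cdot wy$. The adjoint of $\varphi$ is therefore $\varphi^\dagger$, and (iii) follows from~\eqref{eqn:trace} and Propositions~\ref{prop:rational} and~\ref{prop:positive}.
\end{proof}

\begin{corollary} \label{cor:general}
Suppose that, for one prime $\ell_0\ne p$, every numerically trivial motivated correspondence over $k$ is zero on $\ell_0$-adic cohomology. Then the weight--monodromy conjecture holds for all smooth proper varieties over finite extensions of $\Q_p$ and all $\ell\ne p$.
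\end{corollary}
\begin{proof}
After a finite extension of the base field, the cohomology of such a variety is a direct summand of that of a variety with a projective, strictly semistable model \cite{dJ}. The conjecture is insensitive to finite extensions and passes to direct summands.
\end{proof}

\subsection{Varieties of CM type}
\label{sec:cm}

We say that a variety over $k$ is \emph{of CM type} if, after extending the coefficients of motivated correspondences from $\Q$ to some CM field, its motive is a direct summand of a sum of motives of rank one. This property is preserved by products, projective bundles, surjective images, and blowups with centers of CM type. The strong Tate conjecture predicts that it always holds \cite{Milne}.

\begin{example} \label{ex:cm}
The following varieties are of CM type.
\begin{enumerate}[label=(\roman*)]
\item Varieties whose cohomology is spanned by algebraic classes, such as quadrics and flag varieties. Dual bases of algebraic classes give the required projectors.
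\item Abelian varieties, and hence curves. By \cite{Tate}, an abelian variety of dimension $g$ over $k$ has an action, up to isogeny, of a product of CM fields of total degree $2g$. This splits $H^1$, whose tensor powers contain the rest of the cohomology.
\item Surfaces defined over a finite field whose Frobenius has distinct eigenvalues on the orthogonal complement of the N\'eron--Severi group in $H^2$. The eigenvalues lie in a CM field, and $H^1$ and $H^3$ are summands of the motive of a curve.
\end{enumerate}
\end{example}

\begin{lemma} \label{lem:clozel}
Given finitely many varieties of CM type, there is a prime $\ell_0\ne p$ such that every numerically trivial motivated correspondence between them is zero on $\ell_0$-adic cohomology.
\end{lemma}
\begin{proof}
Let $F$ be a Galois CM field that serves for all of the varieties. Choose an unramified $\ell_0$ whose Frobenius element is complex conjugation. Then conjugation preserves each place $\lambda$ of $F$ above $\ell_0$. It suffices to show that a morphism $\varphi=e'\varphi e$ between motives of rank one, nonzero at $\lambda$, is not numerically trivial.

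Write $\ast$ for the composition of $\dagger$ with complex conjugation of the coefficients. Then $\varphi^\ast=e^\ast\varphi^\ast e'^\ast$ is also nonzero at $\lambda$. By Proposition~\ref{prop:positive}, the Hermitian form $\tr(\psi^\ast\psi)$ is semidefinite. Since $\tr e=1$, the projector $e$ is not in its radical, so $\tr(ee^\ast)\ne0$. Likewise $\tr(e'^\ast e')\ne0$. Thus each arrow in
\begin{equation*}
\image e\xrightarrow{\varphi}\image e'\xrightarrow{e'^\ast}\image e'^\ast\xrightarrow{\varphi^\ast}\image e^\ast\xrightarrow{e}\image e
\end{equation*}
is an isomorphism of lines at $\lambda$. Hence $\tr(e\varphi^\ast\varphi)\ne0$.
\end{proof}

Combining the lemma with Theorem~\ref{thm:main}, we have proved the following corollary:

\begin{corollary} \label{cor:cm}
If $S_i$ is of CM type for all $i\ge1$, then conclusions (i), (ii), and (iii) of Theorem~\ref{thm:main} hold for every $\ell\ne p$.
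\end{corollary}

\section{Picard--Lefschetz theory}
\label{sec:picard-lefschetz}

Let $\mathscr X$ be flat and projective over $\mathcal O_K$, with smooth generic fiber $X$ of dimension $n\ge1$. Assume that the only singularities of the geometric special fiber are ordinary double points. At such a point $x$, the model is \'etale-locally given by equating a nondegenerate quadratic form to a constant $b_x$ \cite[XV]{SGA7}. Let $\tilde X_0$ be the blowup of the geometric special fiber at its double points, with exceptional quadrics $Q_x$. When $n=2m+1$, let $C_x$ be the difference of two $m$-planes from opposite rulings of $Q_x$.

\begin{corollary} \label{cor:PL}
The weight--monodromy conjecture holds for $X$ and every $\ell\ne p$. If $n$ is odd, then the lattice
\begin{equation*}
Y=\Bigl\{a\in\bigoplus_x\Z : \sum a_x[C_x]=0\text{ in }H^{n+1}(\tilde X_0,\Q_\ell)\Bigr\}
\end{equation*}
is independent of $\ell$, and we have the following identifications:
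\begin{equation*}
\gr^W_{n+1}H^n(X_{\overline K},\Q_\ell)=Y\otimes\Q_\ell,\qquad\gr^W_{n-1}H^n(X_{\overline K},\Q_\ell)=\Hom(Y,\Q_\ell)
\end{equation*}
Up to sign, $N$ is induced by the integral, positive definite pairing~\eqref{eqn:pairing} on $Y$.
\end{corollary}
\begin{proof}
Extending $K$ multiplies $N$ and $v$ by the same factor. We may therefore assume that the double points are rational and that $v(b_x)=2e_x$ is even. Blowing up $e_x$ times over each $x$ gives a projective, strictly semistable model \cite{Illusie}. Its special fiber consists of $\tilde X_0$ and, for each $x$, a chain of $e_x-1$ bundles of projective lines over $Q_x$ that ends in a smooth quadric. The double locus consists of $e_x$ copies of $Q_x$ for each $x$, and there are no triple intersections. Corollary~\ref{cor:cm} applies.

Let $n=2m+1$. Then $\gr^W_{n+1}H^n$ is the kernel of $\gamma$ on $H^{2m}(S_1,\Q_\ell)$. The group $\gr^W_{n-1}H^n$ is its dual, and $N$ is given by the intersection form of $S_1$. The conditions imposed by the exceptional components say that an element of $\ker\gamma$ is, up to orientation, the same multiple $a_xC_x$ on each copy of $Q_x$. The condition imposed by $\tilde X_0$ is $\sum a_x[C_x]=0$. Since $C_x^2=2(-1)^m$ on $Q_x$, the intersection form is $(-1)^m\sum v(b_x)a_xa'_x$.

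By Theorem~\ref{thm:main}, this kernel is the image of a motivated projector that does not depend on $\ell$. The space $H^{2m}(S_1)$ has a basis of algebraic classes whose dual basis is also algebraic. By Proposition~\ref{prop:rational}, the matrix of the projector in this basis is rational. So the kernel is $Y\otimes\Q_\ell$, with $Y$ independent of $\ell$.
\end{proof}

\appendix
\section{Bundles and covers}
\label{sec:appendix}

In this appendix, $X$ is a connected variety over $k$.

\begin{lemma} \label{lem:bundles}
Let $\zeta$ be an algebraic class of positive codimension. For all sufficiently divisible $n$, and then for all sufficiently large $e$, there are vector bundles $\mathscr E^\pm$ on $X$ with $\ch\mathscr E^\pm=e\pm n\zeta$.
\end{lemma}
\begin{proof}
By Riemann--Roch, a multiple of $\zeta$ is the Chern character of an element of $K_0(X)$. It remains to see that every element of $K_0(X)$ becomes the class of a bundle after adding a large integer. The group $K_0(X)$ is generated by globally generated bundles $\mathscr F$, because $1-[\mathcal O(1)]$ is nilpotent. The kernel of a surjection $\mathcal O^e\to\mathscr F$ has class $e-[\mathscr F]$.
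\end{proof}

\begin{lemma} \label{lem:covers}
Suppose given finitely many ample classes on $X$ and an integer $n>0$. There are a finite surjection $X'\to X$ from a connected variety and a very ample line bundle $B$ on $X'$ such that each of the classes pulls back to the class of a globally generated line bundle times $B^n$.
\end{lemma}
\begin{proof}
We use the covers of Bloch and Gieseker \cite{BG}. A very ample line bundle acquires a globally generated $a$-th root on a smooth connected finite cover, and the root can be taken very ample if $p\nmid a$. Indeed, for $p\nmid a$ we pull back the $a$-th power map of projective space in general coordinates, and for powers of $p$ we use Frobenius.

Fix an ample line bundle $H$. For a large $a$ prime to $p$, the given classes remain ample after subtracting $nH/a$. Successive covers turn these differences into classes of globally generated line bundles. On the last of these covers, choose $a'$ prime to $p$ with $H^{a'}$ very ample, and let $B$ be a very ample $aa'$-th root of it.
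\end{proof}

\end{document}
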